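\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pn}{\mathbb{P}_n}

\begin{document}

\title{Sublinearity of diameter in lattice animals and lattice trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A site animal is a finite connected subset of $\Z^d$ (a polyomino when $d=2$), and a lattice tree is a finite subtree of $\Z^d$. We consider a uniformly chosen animal or tree with $n$ vertices. Its diameter is predicted to grow like a power of $n$ smaller than one, but in two and three dimensions even an $o(n)$ bound appears to have been unknown. We prove a power bound for every $d\ge2$. Outside an event of stretched exponentially small probability, the Euclidean diameter is at most $n^{11/12+\epsilon}$ for $d=2$ and $n^{11/13+\epsilon}$ for $d\ge3$, and the graph diameter is at most $n^{1-(d-1)/(11d)+\epsilon}$. As an application, we improve the exponent in Madras's bound on the number of animals, for almost all $n$. The proof adapts the method by which Damron and Tang apply Aizenman--Burchard arguments without independence. A counting bound takes the place of their bound on passage times.
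\end{abstract}

\section{Introduction}

\subsection{Main result}

This paper is about two classical lattice models of a branched polymer. Fix $d\ge2$. A \emph{site animal} is a finite nonempty set of vertices of $\Z^d$ which induces a connected graph, and we identify it with that graph. A \emph{lattice tree} is a finite nonempty connected subgraph of $\Z^d$ without cycles. We fix one of the two models and call its members \emph{animals}. Everything below holds for both.

Write $|A|$ for the number of vertices of an animal $A$. Let $a_n$ be the number of translation classes of animals with $n$ vertices, and $\Pn$ the uniform measure on these classes. Concatenation gives \cite{Klarner,Klein}
\begin{equation}\label{eq: super}
a_ma_n\le a_{m+n},\qquad \lambda:=\lim_n a_n^{1/n}=\sup_n a_n^{1/n}<\infty .
\end{equation}
Madras \cite{M95} sharpened the resulting bound $a_n\le\lambda^n$ to
\begin{equation}\label{eq: madras}
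a_n\le Cn^{-\theta}\lambda^n,\qquad\text{where } \theta:=\frac{d-1}{d}.
\end{equation}

Our interest is in the shape of a typical animal. Let
\[
W(A)=\max_{x,y\in A}\|x-y\|_\infty
\]
be the \emph{width} of $A$, and let $D(A)$ be its diameter as a graph, so that $W\le D\le n-1$. It is predicted that $W\approx n^\nu$, with $\nu\approx0.64$ for $d=2$ and $\nu=1/2$ for $d=3$ \cite{PS,HNG}. Simulations of trees suggest that $D$ also grows with an exponent smaller than one \cite{JvRM}.

In sufficiently high dimensions, Hara and Slade \cite{HS} proved that a lattice tree has radius of gyration of order $n^{1/4}$. For an exactly solvable continuum model, dimensional reduction \cite{BI} leads to a diameter of order $n^{1/2}$ in $\mathbb{R}^3$ \cite{KW}. Neither method is available on $\Z^2$ or $\Z^3$. There the pattern theorem \cite{M99} gives $D\le(1-c)n$ with high probability, and we know of no earlier proof that $W=o(n)$.

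More is known for the self-avoiding walk, which models an unbranched polymer. Duminil-Copin and Hammond \cite{DCH} proved that it is sub-ballistic and asked for a power bound; see \cite{APPP} for a rate on $\Z^d$ and \cite{KP,OAI} for the hexagonal lattice. The arguments on $\Z^d$ rest on unfolding and on the renewal structure of bridges, and side branches obstruct both. The branched form of their question is the following.

\begin{question}\label{q: main}
Is there $s<1$ such that $\Pn(W\ge n^s)\to0$? Does the same hold for $D$?
\end{question}

We answer both parts affirmatively in all dimensions. Put
\[
\kappa_W=\begin{cases}12,& d=2,\\ 13/2,& d\ge3,\end{cases}
\qquad\qquad \kappa_D=\frac{11d}{d-1}.
\]

\begin{thm}\label{thm: main}
Let $d\ge2$ and let $X$ be $W$ or $D$. There are $C,c>0$ such that for all $n\ge2$ and $v\in(0,1]$,
\begin{equation}\label{eq: main}
\Pn(X\ge vn)\le\exp\left(C\log^2n-c\,v^{\kappa_X}n\right).
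\end{equation}
In particular, for each $s>1-1/\kappa_X$ there is $c'>0$ such that $\Pn(X\ge n^s)\le(1/c')\exp(-n^{c'})$ for all $n$.
\end{thm}

Thus $\nu$, if it exists, is at most $11/12$ in the plane and at most $11/13$ for $d\ge3$. The bound on $D$ can be fed back into Madras's argument.

\begin{cor}\label{cor: count}
If $\theta'<\frac{12}{11}\cdot\frac{d-1}{d}$, then $a_n\le n^{-\theta'}\lambda^n$ for all $n$ outside a set of density zero.
\end{cor}

Some comments on these statements are in order. First, we do not expect any of the exponents to be sharp, and the corollary, unlike \eqref{eq: madras}, is not proved for every $n$. Second, the bound on $D$ has no analogue for walks, since it shows that branching must occur on large scales.

The plan of the proof is taken from the work of Damron and Tang \cite{DT} on geodesics in critical first-passage percolation. Aizenman and Burchard \cite{AB} showed that a curve of nearly linear length has nested ``straight runs'' at many scales, and they excluded such runs by assuming independence. Geodesics do not satisfy that assumption. Damron and Tang showed instead that nested runs would breach a global bound, in their case on the passage time. Uniform animals have no usable independence either, but they do obey the global bound \eqref{eq: madras}. We replace straight runs by \emph{bare runs}, which are stretches of a path that carry no large side branch. If an animal is cut inside nested bare runs, the cut can be located from the pieces alone at little cost. An abundance of such animals would therefore produce more pieces than \eqref{eq: madras} allows.

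\subsection{Notation and tools from enumeration}\label{sec: tools}

Constants $C,c,C_i$ are positive and depend only on $d$, unless we say otherwise. We fix one representative of each translation class, and sums over animals run over these representatives. Set $b_0=1$ and $b_n=a_n\lambda^{-n}$. By \eqref{eq: super},
\begin{equation}\label{eq: b}
b_mb_n\le b_{m+n}\le1,\qquad b_n^{1/n}\to1.
\end{equation}

To treat both models together, we give each animal a spanning tree, called its \emph{skeleton}. A lattice tree is its own skeleton. For site animals, order the edges of $\Z^d$ lexicographically by their midpoints and take the minimal spanning tree. That is, keep an edge of $A$ if and only if its endpoints are not joined in $A$ by a path of smaller edges. This rule commutes with translations. We will use the following facts.
\begin{itemize}
\item \emph{Every subtree $T$ of a skeleton is the skeleton of an animal.} This is clear for lattice trees. For a site animal $A$, let $B$ be the vertex set of $T$. The endpoints of an edge of $T$ are not joined by smaller edges in $A$, and hence not in $B$. So $T$ is contained in the skeleton of $B$, and the two agree because both are spanning trees of $B$.
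\item Consequently, deleting $N$ edges from the skeleton of $A$ splits $A$ into $N+1$ animals, which we call \emph{pieces}. The pieces, in their positions, and the deleted edges determine $A$.
\item Every finite tree $T$ has a \emph{centroid}: a vertex whose deletion leaves components with at most $|T|/2$ vertices each.
\end{itemize}

We also need a lower bound on $b_n$. It is due to Janse van Rensburg \cite{JvR} for trees, and Bui \cite{Bui} proved it for polyominoes. We include a proof covering both models.

\begin{lem}\label{lem: lower}
For $n\ge2$, one has $b_n\ge\exp(-C\log^2n)$.
\end{lem}
\begin{proof}
Take an animal with $n\ge2$ vertices. Delete the edge joining a centroid of its skeleton to the largest adjacent component. Both pieces have at least $n/(4d)$ vertices, and the animal is determined by the pieces, a vertex of each, and a unit vector. Hence $b_n\le2dn^3b_mb_{n-m}$ for some $m$ with $m,n-m\ge n/(4d)$. With $C_0=2d(4d)^6$ and $c_n=C_0n^3b_n$, this gives $c_n\le c_mc_{n-m}$.

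Let $k\ge1$ be an integer. If $c_m\le1/2$ for all $m\in[k,4dk]$, then by induction $c_n\le2^{-n/(4dk)}$ for all $n\ge k$, contrary to \eqref{eq: b}. So some $m\in[k,4dk]$ has $b_m\ge(2C_0m^3)^{-1}$. For $n\ge4d$, take $k=\lfloor n/(4d)\rfloor$ to find $m\in[n/(8d),n]$ with
\[
b_n\ge b_mb_{n-m}\ge(2C_0n^3)^{-1}b_{n-m}.
\]
After $O(\log n)$ repetitions the remaining index is smaller than $4d$, and the lemma follows.
\end{proof}

\subsection{Sketch of proof and outline of paper}

\subsubsection{Argument for bounded side branches}

We first sketch a special case, which is not used later. Consider lattice trees with $n$ vertices that consist of a path with side branches of size at most $M$. Divide the path into blocks of $\ell$ edges, and delete one edge from every second block. If $N$ edges are deleted, there are $\ell^N$ ways of doing so.

The tree can be rebuilt from its pieces once we know where they were attached. Each attachment point lies within distance $O(M)$ of an end of a longest path in its piece, so there are only $O_M(1)$ candidates for it. The pieces have $O(M\ell)$ vertices, so by \eqref{eq: madras} the possible pieces have total weight $\sum_B\lambda^{-|B|}=O_M(\ell^{1-\theta})$. The number of such trees is therefore at most
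\[
\lambda^n\,\ell^{-N}\big(C_M\ell^{1-\theta}\big)^{N+1}.
\]
For large fixed $\ell$, this is exponentially smaller than $\lambda^n$. Comparing choices with preimages in this way is the multi-valued map principle, as used for example in \cite{DCH}.

\subsubsection{Outline of proof of Theorem~\ref{thm: main}}

In general there are side branches of every size. Naming two arbitrary vertices in a piece of size $k$ costs a factor $k^2$, which is more than the argument above can afford. We show that if the path contains a fraction $v$ of all the vertices, then the average cost is only $Cv^{-10}$, however large the pieces are.

This is part of the block estimate, Theorem~\ref{thm: block}. Its other part is the global bound on the weight of the pieces, which gains an extra factor when they are wide. In Section~\ref{sec: argument} we cut a long animal in many blocks at once. When $\ell$ is a large enough power of $1/v$, each block gains a constant factor, and Theorem~\ref{thm: main} follows. Section~\ref{sec: count} proves Corollary~\ref{cor: count}.

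\section{Block estimate}\label{sec: block}

\begin{defi}
A \emph{chain} in an animal $A$ is a sequence of distinct edges $e_1,\dots,e_r$, called \emph{links}, which occur in this order along a self-avoiding path in the skeleton of $A$. Deleting all links splits the skeleton into \emph{cells} $K_0,\dots,K_r$, numbered so that $e_j$ joins $K_{j-1}$ to $K_j$.
\end{defi}

Let $\beta=\min\{d-1,2\}$. For real $k\ge1$ and integer $\ell\ge0$, set
\[
G(k,\ell)=\sum_{B:\,W(B)\ge\ell}\lambda^{-|B|}e^{-|B|/k}.
\]
The goal of this section is the following.

\begin{thm}\label{thm: block}
\begin{enumerate}
\item[(a)] For all $k,\ell\ge1$, one has $G(k,0)\le Ck^{1-\theta}$ and $G(k,\ell)\le Ck\ell^{-\beta}$.
\item[(b)] There are probability measures $q_B$ on the vertices of the animals $B$, compatible with translations, with the following property. For every chain $e_1,\dots,e_r$ in an animal with $n$ vertices, there are $\sigma_1,\dots,\sigma_r\ge1$ satisfying
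\begin{equation}\label{eq: sigma}
\sum_{j=1}^r\sigma_j^{1/10}\le20n
\end{equation}
such that, whenever a set of links including $e_j=\{x,x'\}$ is deleted, the pieces $B\ni x$ and $B'\ni x'$ satisfy
\begin{equation}\label{eq: q}
q_B(x)\,q_{B'}(x')\ge\frac1{36\sigma_j}.
\end{equation}
\end{enumerate}
\end{thm}

Part (a) is prepared in Sections~\ref{sec: join} and \ref{sec: wide}, and part (b) in Section~\ref{sec: dimension}. We assemble the proof in Section~\ref{sec: block_proof}.

\subsection{A bound for the number of joins}\label{sec: join}

The construction here is that of Madras \cite{M95}. Let $\pi:\Z^d\to\Z^{d-1}$ forget the last coordinate. Given animals $A,B$ and a point $y$ of the difference set $\pi(A)-\pi(B)$, some translate $B+(y,h)$ meets $A$. Take the largest $h\in\Z$ for which $B'=B+(y,h)$ is within $\ell^1$-distance $2$ of $A$. The distance is then exactly $2$, because it changes by at most $1$ when $h$ increases by $1$.

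Choose a vertex $z$ adjacent to both $A$ and $B'$, and add it to $A\cup B'$. In the case of trees, also add one edge from $z$ to $A$ and one from $z$ to $B'$. We obtain an animal with $|A|+|B|+1$ vertices, which we call the \emph{join} of the triple $(A,B,y)$. Deleting $z$ from it leaves exactly the two components $A$ and $B'$. Therefore
\begin{equation}\label{eq: preimage}
\text{a join, together with its vertex $z$, arises from at most two triples.}
\end{equation}

There are $2^dd!$ symmetries of $\Z^d$ fixing the origin. Let $J(A,B)$ be the average of $\#(\pi(gA)-\pi(g'B))$ over all pairs $g,g'$ of them, and put $\gamma=(2^dd!)^{-2}$.

\begin{lem}\label{lem: J}
For all animals $A,B$, one has $J(A,B)\ge\gamma|A|^\theta$. If $W(A),W(B)\ge\ell\ge1$, then also $J(A,B)\ge\gamma\ell^\beta$.
\end{lem}
\begin{proof}
It suffices to find one good pair $g,g'$. The difference set has at least $\#\pi(gA)$ points. By the Loomis--Whitney inequality \cite{LW}, some coordinate projection of $A$ to $\Z^{d-1}$ has at least $|A|^{(d-1)/d}$ points, which proves the first claim. For $d=2$ the second claim follows in the same way, since some projection of $A$ is an interval of length at least $\ell$.

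Let $d\ge3$, and project to the first two coordinates. We can choose $g,g'$ so that the images of $gA$ and $g'B$ contain lattice paths $P$ and $Q$ whose displacements $u$ and $w$ satisfy
\[
u_1\ge\ell,\quad u_2\ge0,\qquad w_1\le0,\quad w_2\ge\ell.
\]
The subgroup $\Lambda=\Z u+\Z w$ then has index $u_1w_2-u_2w_1\ge\ell^2$ in $\Z^2$. For any $y\in\Z^2$, the doubly infinite paths $P+\Z u$ and $y+Q+\Z w$ stay within bounded distance of two non-parallel lines. By planarity they share a vertex, so $y\in P-Q+\Lambda$. Hence $P-Q$ meets every coset of $\Lambda$ and has at least $\ell^2$ points. Since $\pi$ retains the first two coordinates, the same lower bound holds for $\pi(gA)-\pi(g'B)$.
\end{proof}

\subsection{Bounds for wide pieces}\label{sec: wide}

Let $a_n(\ell)$ be the number of animals with $n$ vertices and width at least $\ell$. The first bound below is \eqref{eq: madras}. The second is a variant of it, which for $d=2$ is close to Madras's inequality between the counting exponent and $\nu$ \cite{M95}.

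\begin{prop}\label{prop: budget}
For all $n,\ell\ge1$, one has $a_n\le Cn^{-\theta}\lambda^n$ and $a_n(\ell)\le C\ell^{-\beta}\lambda^n$.
\end{prop}
\begin{proof}
Fix $n$ and $\ell$. For the first bound put $f_m=a_m$ and $H=\gamma n^\theta$. For the second put $f_m=a_m(\ell)$ and $H=\gamma\ell^\beta$. In both cases the class counted by $f_m$ is invariant under the lattice symmetries. So by Lemma~\ref{lem: J}, for $m\ge n$ there are at least $Hf_m^2$ triples $(A,B,y)$ with $A$ and $B$ in this class. Their joins are counted by $f_{2m+1}$.

In such a join, $z$ is the only vertex whose deletion leaves two components of size $m$. Indeed, deleting any other vertex leaves $z$ in a component of size at least $m+1$. By \eqref{eq: preimage}, $2f_{2m+1}\ge Hf_m^2$. The numbers $x_m=Hf_m\lambda^{-m-1}/2$ thus satisfy $x_{2m+1}\ge x_m^2$ for $m\ge n$, and they are bounded because $f_m\le\lambda^m$. This forces $x_n\le1$, that is, $f_n\le2\lambda^{n+1}/H$.
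\end{proof}

\subsection{Dimension bounds}\label{sec: dimension}

\subsubsection{An inequality of Aizenman--Burchard type}

Fix a chain with cells $K_0,\dots,K_r$. Write $m_j=|K_j|\ge1$ and $S(t,j)=m_t+\dots+m_j$, and set $n=S(0,r)$. For $0\le t\le r$, define
\[
\Pi_t^+=m_t^2\prod_{j=t+1}^r\left(1+\frac{m_j^2}{S(t,j-1)^2}\right),
\qquad
\Pi_t^-=m_t^2\prod_{j=0}^{t-1}\left(1+\frac{m_j^2}{S(j+1,t)^2}\right).
\]

These products measure the failure of nested bare runs. Moving to the right from $K_t$, each cell that is as large as all the mass seen so far multiplies $\Pi_t^+$ by at least $2$. If all cells have equal size, on the other hand, the product over $j$ stays bounded. So $\log\Pi_t^+$ roughly counts the scales at which the run starting from $K_t$ is interrupted.

The next proposition shows that if this happens at a positive fraction of scales for most $t$, then $n$ is at least a power of $r$ larger than one. It plays the role of the capacity bound in \cite{AB,DT}. It is also a discrete, one-sided form of the exponential integrability of the Marcinkiewicz integral \cite{Zygmund}. We give a direct proof with explicit constants.

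\begin{prop}\label{prop: runs}
One has $\sum_{t=0}^r(\Pi_t^+)^{1/5}\le20n$, and the same bound holds for $\Pi^-$.
\end{prop}
\begin{proof}
By symmetry it suffices to treat $\Pi^+$. For $0\le t\le j\le r$, put
\[
w_t^{j}=\frac1{20}\,m_t^{2/5}\prod_{i=t+1}^j\left(1+\frac{m_i^2}{S(t,i-1)^2}\right)^{1/5}.
\]
We show by induction on $j$ that
\begin{equation}\label{eq: induction}
\sum_{t=p}^jw_t^{j}\le S(p,j)\qquad\text{for all } 0\le p\le j.
\end{equation}
The case $p=0$, $j=r$ is the proposition. The case $p=j$ always holds, since $w_j^j\le m_j/20$. In particular \eqref{eq: induction} holds for $j=0$.

Assume \eqref{eq: induction} for some $j<r$. Let $m=m_{j+1}$ and $\phi(s)=(1+m^2/s^2)^{1/5}-1$. Then for $t\le j$,
\[
w_t^{j+1}=w_t^j\big(1+\phi(S(t,j))\big).
\]
The function $\phi$ is positive and decreasing, so $t\mapsto\phi(S(t,j))$ is positive and increasing on $\{0,\dots,j\}$. It is therefore a nonnegative combination of the indicators $\mathbf{1}_{\{t\ge p\}}$. Applying \eqref{eq: induction} to each of them, and then comparing the sum with an integral, we get
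\[
\sum_{t=0}^jw_t^j\,\phi(S(t,j))\le\sum_{t=0}^jm_t\,\phi(S(t,j))\le\int_0^\infty\phi(s)\,ds.
\]
Substituting $s=m/x$ and integrating by parts,
\[
\int_0^\infty\phi(s)\,ds=\frac{2m}5\int_0^\infty\frac{dx}{(1+x^2)^{4/5}}
=\frac{\Gamma(1/2)\,\Gamma(3/10)}{5\,\Gamma(4/5)}\,m=(0.910\ldots)\,m\le\frac{19}{20}\,m.
\]
Hence, for every $p\le j$,
\[
\sum_{t=p}^{j+1}w_t^{j+1}\le S(p,j)+\frac{19}{20}\,m+\frac1{20}\,m=S(p,j+1).
\]
This completes the induction.
\end{proof}

\subsubsection{Bare runs have conspicuous ends}

We now define $q_B$. Root the skeleton of $B$ at its lexicographically smallest centroid $o$. Let $n_x$ be the number of descendants of $x$, where $x$ counts as its own descendant, and put
\[
R_x=1+\sum_{y\text{ a child of }x}n_y^2 .
\]
A walker starts at $o$. When it is at $x$, it stops with probability $1/R_x$, and it moves to the child $y$ with probability $n_y^2/R_x$. Let $q_B$ be the law of the vertex where it stops. This definition is compatible with translations. Because the sizes are squared, small side branches attract the walker very little.

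\begin{lem}\label{lem: walker}
Let $y$ be a descendant of $x$. Starting from $x$, the walker visits $y$ with probability at least
\[
\left(1+\frac{(n_x-n_y)^2}{n_y^2}\right)^{-1},
\]
and it stops at $y$ with probability at least $n_x^{-2}$.
\end{lem}
\begin{proof}
If $y$ is a child of $x$, then $R_x\le n_y^2+(n_x-n_y)^2$, which gives the first bound. The general case follows by induction on the distance from $x$ to $y$, since for $s>0$ and $a,b\ge0$,
\[
\left(1+\frac{a^2}{s^2}\right)\left(1+\frac{b^2}{(s+a)^2}\right)\le1+\frac{a^2+b^2}{s^2}\le1+\frac{(a+b)^2}{s^2}.
\]
For the second bound, note that $R_y\le n_y^2$. The probability of stopping at $y$ is thus at least $(n_y^2+(n_x-n_y)^2)^{-1}\ge n_x^{-2}$.
\end{proof}

\begin{prop}\label{prop: ends}
Let $t\le t'$, and let $B$ be the piece formed by the cells $K_t,\dots,K_{t'}$ and the links between them. Then
\[
q_B(x)\ge\frac1{6\Pi_t^+}\quad\text{for all }x\in K_t,\qquad
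q_B(x)\ge\frac1{6\Pi_{t'}^-}\quad\text{for all }x\in K_{t'}.
\]
\end{prop}
\begin{proof}
By symmetry we only prove the first bound. By Section~\ref{sec: tools}, the skeleton of $B$ is the union of these cells and links. Suppose that $o\in K_j$. The cells of $B$ after $K_j$ form a connected set avoiding $o$, so they contain at most $|B|/2$ vertices. Hence
\begin{equation}\label{eq: centroid}
|B|\le2S(t,j).
\end{equation}
If $j=t$, then Lemma~\ref{lem: walker} gives $q_B(x)\ge|B|^{-2}\ge(4m_t^2)^{-1}$, which is enough.

Suppose that $j>t$. For $t\le i<j$, let $y_i$ be the endpoint of $e_{i+1}$ in $K_i$. The descendants of $y_i$ are exactly the vertices of $K_t\cup\dots\cup K_i$, so $n_{y_i}=S(t,i)$. To stop at $x$, the walker must pass through $y_{j-1},\dots,y_t$ in turn. We apply Lemma~\ref{lem: walker} to each stage.

Write $S=S(t,j-1)$. By \eqref{eq: centroid}, $|B|-S\le S+2m_j$. Also $1+(1+2u)^2\le6(1+u^2)$ for all real $u$. So the walker goes from $o$ to $y_{j-1}$ with probability at least
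\[
\frac16\left(1+\frac{m_j^2}{S(t,j-1)^2}\right)^{-1}.
\]
For $t<i<j$, it goes from $y_i$ to $y_{i-1}$ with probability at least $(1+m_i^2/S(t,i-1)^2)^{-1}$. From $y_t$, it stops at $x$ with probability at least $m_t^{-2}$. The product of these bounds is at least $1/(6\Pi_t^+)$, because the remaining factors in $\Pi_t^+$ are at least one.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: block}}\label{sec: block_proof}

Part (a) follows from Proposition~\ref{prop: budget} and the bounds
\[
\sum_{s\ge1}s^{-\theta}e^{-s/k}\le\Gamma(1-\theta)\,k^{1-\theta},\qquad \sum_{s\ge1}e^{-s/k}\le k.
\]
For part (b), put $\sigma_j=\Pi_{j-1}^-\Pi_j^+$. Proposition~\ref{prop: runs} and the Cauchy--Schwarz inequality give \eqref{eq: sigma}. If a set of links including $e_j$ is deleted, then one endpoint of $e_j$ lies in a piece whose last cell is $K_{j-1}$, and the other lies in a piece whose first cell is $K_j$. So Proposition~\ref{prop: ends} gives \eqref{eq: q}. \qed

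\section{Block argument: proof of Theorem~\ref{thm: main}}\label{sec: argument}

Since $X$ is an integer, we may increase $v$ and assume that $r=vn$ is an integer in $[1,n]$. Let $\mathcal F$ be the set of animals with $n$ vertices and $X\ge r$. We will show that
\begin{equation}\label{eq: goal}
\lambda^{-n}\#\mathcal F\le Cn\exp\left(-c\,v^{\kappa_X}n\right).
\end{equation}
Dividing by $b_n$ and using Lemma~\ref{lem: lower} then gives \eqref{eq: main}. The last statement of the theorem follows by taking $v=n^{s-1}$ when $s\le1$, and it is trivial when $s>1$.

For each $A\in\mathcal F$ we fix one chain with $r$ links, as follows.
\begin{itemize}
\item If $X=D$, then the skeleton contains a self-avoiding path with at least $r$ edges. We take its first $r$ edges.
\item If $X=W$, then there are $x,y\in A$ and a coordinate $i$ with $y_i-x_i\ge r$. Follow the skeleton from $x$ to $y$, and let $e_j$ be the edge along which the $i$-th coordinate first reaches $x_i+j$. With this choice, a piece containing $\ell$ consecutive links has width at least $\ell$.
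\end{itemize}

Let $\ell\ge1$ be an integer, to be chosen below, and suppose for now that $r\ge3\ell$. Set $N=\lfloor r/(3\ell)\rfloor$ and $k=n/N$. Then
\begin{equation}\label{eq: N}
(2N+1)\ell\le r,\qquad N\ell\ge r/6,\qquad 1\le k\le6\ell/v.
\end{equation}
Write $G=G(k,\ell)$ if $X=W$, and $G=G(k,0)$ if $X=D$. Define the blocks
\[
I_i=\{(i-1)\ell+1,\dots,i\ell\},\qquad 1\le i\le2N+1.
\]

For $1\le i\le N$, choose $j_i\in I_{2i}$ and delete the link $e_{j_i}$. This splits $A$ into pieces $B_0,\dots,B_N$. The piece $B_i$ contains all links indexed by $I_{2i+1}$, so it is one of the animals in the sum defining $G$. Let $x_i\in B_{i-1}$ and $x_i'\in B_i$ be the endpoints of $e_{j_i}$. The \emph{code} of $(A,j_1,\dots,j_N)$ consists of the translation classes of the pieces, the positions of $x_i$ and $x_i'$ within their pieces, and the unit vectors $x_i'-x_i$. We give it the weight
\[
\prod_{i=0}^N\lambda^{-|B_i|}e^{-|B_i|/k}\ \prod_{i=1}^Nq_{B_{i-1}}(x_i)\,q_{B_i}(x_i').
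\]

The code determines $A$, and hence the chain we fixed in $A$. The sizes of the pieces then determine $j_1,\dots,j_N$. So different tuples $(A,j_1,\dots,j_N)$ have different codes. Since each $q_B$ is a probability measure, the total weight of all codes is at most $(2d)^NG^{N+1}$.

Next we bound from below the total weight of the codes of a single $A$. The first product in the weight equals $\lambda^{-n}e^{-N}$. By \eqref{eq: q}, the total is at least
\[
\lambda^{-n}(36e)^{-N}\prod_{i=1}^N\ \sum_{j\in I_{2i}}\sigma_j^{-1}.
\]
Let $I=I_2\cup I_4\cup\dots\cup I_{2N}$, which has $N\ell$ elements. We apply the inequality of arithmetic and geometric means first in each block and then on $I$. With \eqref{eq: sigma} and \eqref{eq: N}, this gives
\[
\prod_{i=1}^N\ \sum_{j\in I_{2i}}\sigma_j^{-1}
\ge\ell^N\Big(\prod_{j\in I}\sigma_j^{1/10}\Big)^{-10/\ell}
\ge\ell^N\left(\frac{20n}{N\ell}\right)^{-10N}
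\ge\ell^N\left(\frac v{120}\right)^{10N}.
\]
Summing over $A\in\mathcal F$ and comparing with the upper bound, we obtain
\begin{equation}\label{eq: compare}
\lambda^{-n}\#\mathcal F\le G\left(C_1\,G\,\ell^{-1}v^{-10}\right)^N.
\end{equation}

By Theorem~\ref{thm: block}(a) and \eqref{eq: N}, we have $G\le Cn$, and there is $C_2\ge1$ such that
\[
C_1\,G\,\ell^{-1}v^{-10}\le C_2\,\ell^{-\alpha}v^{-\mu},\qquad\text{where }
(\alpha,\mu)=\begin{cases}(\beta,\,11)&\text{if }X=W,\\ (\theta,\,11-\theta)&\text{if }X=D.\end{cases}
\]
In both cases $1+\mu/\alpha=\kappa_X$. Now choose $\ell=\lceil(eC_2v^{-\mu})^{1/\alpha}\rceil$, so that
\[
r/\ell\ge c\,v^{1+\mu/\alpha}n=c\,v^{\kappa_X}n.
\]
If $r\ge3\ell$, then \eqref{eq: compare} gives $\lambda^{-n}\#\mathcal F\le Cne^{-N}\le Cne^{-r/(6\ell)}$. If $r<3\ell$, the same bound holds after enlarging $C$, because $\lambda^{-n}\#\mathcal F\le1$. This proves \eqref{eq: goal} and the theorem. \qed

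\section{Counting animals: proof of Corollary~\ref{cor: count}}\label{sec: count}

We join animals of unequal sizes, and use the diameter to bound the number of places at which a join can be undone. Hammond \cite{Hammond} used the same idea for self-avoiding polygons.

We may assume that $\theta'>0$. Fix $\rho>1-\theta/11$ with $\theta'<\theta+1-\rho$. Constants in this section may depend on $\rho$. Since $\kappa_D=11/\theta$, Theorem~\ref{thm: main} shows that the mean of $D+1$ under $\Pn$ is at most $Cn^\rho$. For integers $k\ge1$, put
\[
U(k)=\sum_{k\le m<2k}b_m .
\]

Consider all triples $(A,B,y)$ as in Section~\ref{sec: join} with $|A|,|B|\in[k,2k)$, each weighted by $\lambda^{-|A|-|B|-1}$. By Lemma~\ref{lem: J}, their total weight is at least $\gamma\lambda^{-1}k^\theta U(k)^2$. Their joins have sizes in $[2k,4k)$.

We claim that a given animal $A'$ is the join of at most $6(D(A')+1)$ of these triples. Take a breadth-first spanning tree of $A'$, from any root. Its depth is at most $D(A')$. If deleting $z$ from $A'$ leaves two components of size at least $k$, then one of them avoids the root and consists of descendants of $z$. The set of vertices with at least $k$ descendants is closed under taking parents. Those of its elements that have no child in the set have disjoint sets of descendants, so there are at most three of them, as $|A'|<4k$. The set therefore has at most $3(D(A')+1)$ elements, and the claim follows from \eqref{eq: preimage}.

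Summing over $A'$, we find that
\[
U(2k)\ge c_1k^{\theta-\rho}U(k)^2 .
\]
So $V(k)=c_1(2k)^{\theta-\rho}U(k)$ satisfies $V(2k)\ge V(k)^2$. Since $U(k)\le k$, the sequence $V(2^jk)$ grows at most geometrically in $j$, and this forces $V(k)\le1$. Hence $U(k)\le Ck^{\rho-\theta}$. The number of $m\in[k,2k)$ with $b_m>m^{-\theta'}$ is then at most
\[
(2k)^{\theta'}U(k)=O\big(k^{\theta'+\rho-\theta}\big)=o(k).
\]
Summing over dyadic $k$ completes the proof. \qed

\end{document}
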